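\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathbf{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\obj}{\mathrm{obj}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\setlist{itemsep=0pt,topsep=4pt}

\title{A 1.35-Approximation for Correlation Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correlation Clustering asks for a partition of the vertices of a graph with as few disagreements as possible, where a disagreement is an edge between two parts or a non-edge inside a part.

Cohen-Addad, Lolck, Pilipczuk, Thorup, Yan and Zhang [STOC'24] obtained the ratio $1.847$ in sublinear time and in the streaming model, and $1.876$ in a constant number of rounds of Massively Parallel Computation (MPC). The best ratio known today is $1.3865+\eps$, due to Garc\'ia-Soriano and Schohn. They round the cluster LP, whose integrality gap is at least $4/3$, and their analysis is computer-assisted.

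We round the cluster LP within a factor $1.35$, with a proof that can be checked by hand. This determines its integrality gap up to an additive $1/60$. It yields a $(1.35+\eps)$-approximation in polynomial time, in $\tilde O(|V|)$ time, in one streaming pass with $\tilde O(|V|)$ space, and in a constant number of MPC rounds. Earlier algorithms run two rounding procedures separately and keep the better result. We stop the first procedure early and apply the second to the vertices that remain.
\end{abstract}

\section{Introduction}

In Correlation Clustering we are given a graph $G=(V,E)$ whose edges mark the similar pairs of elements. A partition of $V$ pays one unit for each edge that it cuts and one for each non-edge that it keeps inside a part. We want the cheapest partition. We write $\opt$ for its cost, $n=|V|$ and $m=|E|$.

Bansal, Blum and Chawla~\cite{BBC} gave the first constant approximation. Charikar, Guruswami and Wirth~\cite{CGW} proved APX-hardness and reached the ratio $4$. Ailon, Charikar and Newman~\cite{ACN} introduced pivoting, which gives $3$ on its own and $2.5$ when guided by the metric LP. Chawla, Makarychev, Schramm and Yaroslavtsev~\cite{CMSY} improved this to $2.06$, close to the lower bound of $2$ on the gap of that LP. Sherali--Adams relaxations then gave $1.994+\eps$~\cite{CLN} and $1.73+\eps$~\cite{CLLN}.

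Cao, Cohen-Addad, Lee, Li, Newman and Vogl~\cite{Cao24} unified these approaches in the \emph{cluster LP}, which has one variable per possible cluster. They showed how to solve it approximately and how to round it within $1.485$. (The ratio $1.437$ in their conference version was later corrected.) They also proved that its integrality gap is at least $4/3$. In July 2026, Garc\'ia-Soriano and Schohn~\cite{GS} improved the rounding to $1.3865$. Both of these upper bounds rely on computer verification.

\subsubsection*{Efficient algorithms}

A parallel line of work asks which ratios survive when time, space or communication is limited. Cohen-Addad, Lolck, Pilipczuk, Thorup, Yan and Zhang~\cite{CCC} used local search to obtain $2-2/13+\eps$ in sublinear time and in the streaming model. They obtained $2-1/8+\eps$ in a constant number of MPC rounds with $n^\delta$ memory per machine.

Cao et al.~\cite{Cao25} later solved the cluster LP in sublinear time, and Assadi, Khanna and Putterman~\cite{AKP} showed that every polynomial-time ratio carries over to streams. Together with~\cite{GS}, these results give $1.3865+\eps$ in both models. The solver of~\cite{Cao25} also runs in MPC, but their rounding theorem is sequential. To our knowledge, $2-1/8+\eps$ is still the best ratio stated for that model.

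\subsection{Our Results}

Our main result is a better rounding of the cluster LP.

\begin{theorem}\label{thm:round}
Given a feasible solution $z$ of the cluster LP, one can compute a random clustering of expected cost at most $1.35\,\obj(z)$, in time polynomial in $n$ and the size of $z$. In particular, the integrality gap of the cluster LP lies between $4/3$ and $27/20$.
\end{theorem}

We also show how to carry out the rounding locally. With known LP solvers, this improves the ratio in every model considered in~\cite{CCC}.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, a $(1.35+\eps)$-approximation for Correlation Clustering can be computed
\begin{enumerate}[label=(\roman*)]
\item w.h.p., in time $2^{\poly(1/\eps)}n^{O(1)}$;
\item in expectation, in expected time $\tilde O(2^{\poly(1/\eps)}n)$ in the sublinear model;
\item w.h.p., in one streaming pass with $\tilde O(n)$ space and polynomial time;
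\item w.h.p., for any constant $\delta>0$, in $\poly(1/\eps)$ MPC rounds with $O(n^\delta)$ memory per machine and $\tilde O(2^{\poly(1/\eps)}(m+n))$ total memory.
\end{enumerate}
\end{theorem}

Part (ii) uses the sublinear model of~\cite{Cao25}, which allows edge queries in addition to the degree and neighbor queries of~\cite{CCC}.

Theorem~\ref{thm:round} removes more than two thirds of the distance between the previous bound and $4/3$. We do not reach $4/3$, and whether it is the exact integrality gap remains open.

\subsection{Techniques}

For a pair $uv$, let $x\in[0,1]$ be the extent to which the LP separates $u$ from $v$.

\paragraph{Two known procedures.}
\emph{Cluster-based rounding} repeatedly samples a set from the LP solution and makes a cluster of its unclustered vertices. It separates a pair with probability $2x/(1+x)$. This is within $4/3$ of the LP cost for non-edges and for edges with $x\ge1/2$, but it loses a factor of up to $2$ on short edges. \emph{Pivot-based rounding} grows a cluster around a random vertex. It can be made cheap on short edges, provided that long edges and non-edges are charged much more than their LP cost. The algorithms of~\cite{CLLN,Cao24,GS} run both procedures, and are analyzed as if a coin chose between them.

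\paragraph{Running them in sequence.}
With a coin, all pairs are equally likely to be handled by pivoting. We instead run cluster-based rounding in continuous time, stop it at time $\ln2.6$, and pivot on what is left. A pair now reaches the pivoting phase with probability $2.6^{-(1+x)}$. This is about $0.38$ for $x=0$, but only about $0.15$ for $x=1$. So the first phase passes on the pairs that pivoting helps more often than those that it hurts, and pivoting may charge the latter far more heavily.

\paragraph{A pivot rule with one shared threshold.}
As in~\cite{CLN,Cao24}, the pivot samples an LP cluster $S$ containing it. Garc\'ia-Soriano and Schohn let close neighbors outside $S$ join as well, using independent coins. We admit close neighbors from outside $S$ and also reject distant neighbors inside $S$, and one random threshold governs all these decisions. The joint law of two neighbors then has a simple form.

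The analysis uses triangle charging~\cite{ACN,CMSY} with budgets~\cite{Cao24}. It moves charge between triangles by adding a nonnegative variance. That device comes from the covariance constraints of~\cite{Cao24} and the variance certificate of~\cite{GS}. Thanks to the larger budgets, the unweighted variance of the number of joining neighbors is enough for us.

\paragraph{Efficient implementations.}
Pivoting is sequential. To parallelize it, we group vertices by the size of their LP clusters, give each vertex a deadline, and cut off long chains of dependent pivots. The last step follows the truncation of random greedy algorithms in~\cite{NO,BCMT}.

\subsection{Further Related Work}

Correlation Clustering is hard to approximate below $24/23$ under randomized reductions~\cite{Cao24}. With arbitrary weights it is equivalent to Multicut and has an $O(\log n)$-approximation~\cite{CGW,DEFI}. Cluster-based rounding is a relative of the Kleinberg--Tardos rounding for metric labeling~\cite{KT}. We describe it with exponential clocks, as in~\cite{BNS}.

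\section{Preliminaries}

\paragraph{The cluster LP.}
A feasible solution assigns a weight $z_S\ge0$ to each nonempty $S\subseteq V$, so that $\sum_{S\ni u}z_S=1$ for all $u\in V$. Define
\[
y_{uv}=\sum_{S\supseteq\{u,v\}}z_S,\qquad x_{uv}=1-y_{uv},\qquad
\obj(z)=\sum_{uv\in E}x_{uv}+\sum_{uv\in\binom V2\setminus E}y_{uv}.
\]
The minimum of $\obj(z)$ is at most $\opt$. We call $x_{uv}$ the \emph{length} of $uv$. It is the weight of the sets that contain $u$ but not $v$.

\begin{theorem}[\cite{GS}]\label{thm:gs}
In time $2^{\poly(1/\eps)}n^{O(1)}$ one can compute a feasible $z$ of polynomial support whose value is at most $1+\eps$ times the LP optimum.
\end{theorem}

\paragraph{Conventions.}
We write $\xi_+=\max\{\xi,0\}$. We often use $\alpha\xi-\gamma\xi^2\le\alpha^2/(4\gamma)$, for $\gamma>0$, without comment.

\subsection{Sublinear, streaming and MPC models}

A sublinear algorithm may ask, in constant time, for the degree of a vertex, for its $i$th neighbor, or whether a given pair is an edge. A streaming algorithm sees the edges once, in arbitrary order. In MPC the edges are spread over machines with $O(n^\delta)$ memory each, which exchange messages in synchronous rounds. Sorting, prefix sums and broadcasting take $O(1)$ rounds for constant $\delta$~\cite{GSZ}. We use the following two results.

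\begin{theorem}[{\cite[Theorem 1]{Cao25}}]\label{thm:fastlp}
For small enough constants $\eps,\delta>0$ there is $\Delta=\poly(\eps)$ with the following property. One can compute a feasible $z$ with $\E[\obj(z)]\le(1+\eps)\opt$ whose nonzero entries are all at least $\Delta$. This takes time $\tilde O(2^{\poly(1/\eps)}n)$ in the sublinear model. In MPC it takes $\poly(1/\eps)$ rounds, $O(n^\delta)$ memory per machine and $\tilde O(2^{\poly(1/\eps)}m)$ total memory.
\end{theorem}

\begin{theorem}[\cite{AKP}]\label{thm:akp}
Suppose that Correlation Clustering has a polynomial-time $\alpha$-approximation. Then an $(\alpha+o(1))$-approximation can be found w.h.p.\ in one streaming pass, with $\tilde O(n)$ space and polynomial time.
\end{theorem}

\section{Rounding in Two Phases}\label{sec:alg}

A neighbor of the pivot at length $x$ will stay out of the pivot's cluster with probability
\[
q(x)=\begin{cases}
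0 & 0\le x\le \frac7{22},\\[2pt]
\frac12-\frac{11}4\left(\frac12-x\right) & \frac7{22}\le x\le\frac12,\\[2pt]
\frac12+\frac94\left(x-\frac12\right) & \frac12\le x\le\frac{13}{18},\\[2pt]
1 & \frac{13}{18}\le x\le1,
\end{cases}
\]
and will join it with probability $p(x)=1-q(x)$. Put $h(0)=h(1)=0$ and
\[
h(x)=\begin{cases}q(x)/x&0<x\le\frac12,\\ p(x)/(1-x)&\frac12\le x<1,\end{cases}
\qquad\qquad
r(y)=\begin{cases}3y(1-y)&0\le y\le\frac12,\\ \frac34&\frac12\le y\le1.\end{cases}
\]

\begin{tcolorbox}
\textbf{Pivot-Step$(u,W)$}, where $W\ni u$ is a set of unclustered vertices
\begin{itemize}
\item Sample a set $S\ni u$ with probability $z_S$, and independently a uniform $\theta\in[0,1)$.
\item For each $v\in W$ with $uv\in E$:
\begin{itemize}
\item if $\theta<h(x_{uv})$, then $v$ joins if and only if $v\in S$;
\item otherwise $v$ is \emph{forced}, and it joins if and only if $x_{uv}<1/2$.
\end{itemize}
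\item Each $v\in W\setminus\{u\}$ with $uv\notin E$ joins independently with probability $r(y_{uv})$.
\item Form a cluster from $u$ and the vertices that joined.
\end{itemize}
\textbf{Two-Phase-Rounding$(z)$}
\begin{itemize}
\item \emph{Phase 1.} Give each set $S$ in the support of $z$ an independent exponential clock of rate $z_S$. Go through the sets that ring before time $\ln2.6$, in order of time. For each, form a cluster from its unclustered vertices.
\item \emph{Phase 2.} While the set $W$ of unclustered vertices is nonempty, choose $u\in W$ uniformly at random and run Pivot-Step$(u,W)$.
\end{itemize}
\end{tcolorbox}

A neighbor at length $x\le1/2$ stays out with probability $h(x)x=q(x)$. A neighbor at length $x\ge1/2$ joins with probability $h(x)(1-x)=p(x)$. So the marginals are as announced.

A pair is \emph{decided} when the first of its endpoints is clustered. At that moment we know whether it is a disagreement. We give each pair a \emph{budget}
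\[
\beta_{uv}=\begin{cases}B(x_{uv})&uv\in E,\\ 2r(y_{uv})&uv\notin E,\end{cases}
\qquad\text{where } B(x)=2.8\,x^2 .
\]
The main work is to show that these budgets pay for Phase 2.

\begin{lemma}\label{lem:step}
Let $W\subseteq V$ be nonempty, and run Pivot-Step$(u,W)$ for a uniformly random $u\in W$. Consider the pairs inside $W$ that this step decides. The expected number of disagreements among them is at most the expected sum of their budgets.
\end{lemma}

\subsection{From the budgets to the ratio $1.35$}

\begin{proof}[Proof of Theorem~\ref{thm:round}, assuming Lemma~\ref{lem:step}]
Fix a pair of length $x$, and let $y=1-x$ and $A=A(x)=2.6^{1+x}$. The sets containing both endpoints have weight $y$, and those containing exactly one have weight $2x$. Hence the pair survives Phase 1 undecided with probability $1/A$. Given that it is decided in Phase 1, it is separated with probability $2x/(1+x)$.

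By Lemma~\ref{lem:step}, the expected cost of Phase 2 is at most the total budget of the surviving pairs. It therefore suffices to prove
\begin{align}
\Big(1-\frac1A\Big)\frac{2x}{1+x}+\frac{B(x)}A&\le1.35\,x,\label{eq:edge}\\
\Big(1-\frac1A\Big)\frac{y}{2-y}+\frac{2r(y)}A&\le1.35\,y.\label{eq:nonedge}
\end{align}

\emph{Edges.} For $x>0$, inequality~\eqref{eq:edge} is equivalent to $A(x)(27x-13)\ge56x^2+56x-40$. Let $2.6+\mu x$ be the line that meets $A(x)$ at $x=0$ and $x=13/27$, so $\mu=3.15\ldots$. By convexity, $A$ is below this line on $[0,13/27]$ and above it afterwards. So we may replace $A$ by the line, and it remains to show
\[
(27\mu-56)x^2-(13\mu-14.2)x+6.2\ge0 .
\]
The discriminant $(13\mu-14.2)^2-24.8(27\mu-56)$ is convex in $\mu$, and it is negative at $\mu=3$ and at $\mu=3.2$. This proves~\eqref{eq:edge}.

\emph{Non-edges.} For $0<y\le1/2$, inequality~\eqref{eq:nonedge} is equivalent to
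\[
A\Big(1.35-\frac1{2-y}\Big)+\frac1{2-y}-6(1-y)\ge0 .
\]
We have $A\ge6.76\exp(-y)\ge1.69(2-y)^2$. So the left side is at least
\[
1.69(2-y)(1.7-1.35y)+0.5-6(1-y)=0.246-1.436y+2.2815y^2,
\]
which is positive because its discriminant is negative.

For $y\ge1/2$ we have $1/A=2.6^{y-2}\le y/2$, by convexity and the values at $y=1/2$ and $y=1$. The left side of~\eqref{eq:nonedge} increases with $1/A$, so it is at most $y/2+3y/4\le1.35y$.

The lower bound $4/3$ on the gap is from~\cite{Cao24}.
\end{proof}

\subsection{From triangles to the budgets}

We first record some properties of our functions. Let $e(x)=B(x)-\frac43q(x)$.

\begin{observation}\label{obs}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The function $h$ is nondecreasing on $[0,\frac12]$ and nonincreasing on $[\frac12,1]$, with $h(\frac12)=1$. Also, $h(x)\le h(1-x)$ for $x\le\frac12$.
\item For $0\le s\le\frac2{11}$ and $0\le g\le\frac29$,
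\[
e(\tfrac12-s)=\tfrac1{30}+\tfrac{13}{15}s+2.8s^2,\qquad
e(\tfrac12+g)=\tfrac1{30}-\tfrac15g+2.8g^2 .
\]
Hence $e\ge0$ on $[0,1]$ and $e\ge\frac5{168}$ on $[\frac7{22},1]$.
\item $B(x)\ge q(x)$ for all $x$, and $B(x)\ge q(x)+\frac16$ whenever $q(x)>0$.
\item $q(\frac12+g)\le\frac12+\frac94g$ for $g\ge-\frac2{11}$, and $q(x)\le2.1x^2$ for all $x$.
\end{enumerate}
\end{observation}

\begin{proof}
Where it is nonzero, $h$ equals $\frac{11}4-\frac7{8x}$ on the left half of $[0,1]$ and $\frac94-\frac5{8(1-x)}$ on the right half. Together with $q(x)\le p(1-x)$ for $x\le\frac12$, this gives (a). Part (b) is a substitution, with $\frac1{30}-\frac1{280}=\frac5{168}$. On the two sloped pieces, $B-q$ equals $0.2-0.05s+2.8s^2$ and $0.2+0.55g+2.8g^2$, and it increases after $\frac{13}{18}$. This gives (c). The first claim in (d) holds because $q$ is concave on $[\frac7{22},1]$. The second follows because $2.1x^2-\frac94x+\frac58$ has negative discriminant.
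\end{proof}

Fix $W$. For a step with pivot $u$, let $X^u_v$ be the indicator that $v$ joins, and put
\[
\Gamma_u(vw)=\Pr[vw\text{ is decided and is a disagreement}]-\beta_{vw}\Pr[vw\text{ is decided}].
\]
For distinct $u,v,w$, let $K_u(vw)=\mathrm{Cov}(X^u_v,X^u_w)$ if $uv$ and $uw$ are both edges, and $K_u(vw)=0$ otherwise. Define
\[
\Psi(uvw)=\Gamma_u(vw)+\Gamma_v(uw)+\Gamma_w(uv)+\tfrac43\big(K_u(vw)+K_v(uw)+K_w(uv)\big).
\]

\begin{lemma}\label{lem:tri}
$\Psi(uvw)\le0$ for all distinct $u,v,w\in W$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}, assuming Lemma~\ref{lem:tri}]
We must show that $\sum_{u\in W}\sum_{vw\in\binom W2}\Gamma_u(vw)\le0$. Add to this sum the nonnegative quantity
\[
\frac23\sum_{u\in W}\mathrm{Var}\Big(\sum_{v\in W:\,uv\in E}X^u_v\Big)
\]
and expand the variances. The terms with three distinct vertices add up to $\sum_{uvw}\Psi(uvw)\le0$.

One term remains for each ordered pair $(u,v)$. For a non-edge it is $\Gamma_u(uv)=r(y_{uv})-2r(y_{uv})\le0$. For an edge it is $q-B+\frac23q(1-q)$, evaluated at $x_{uv}$. This is at most $0$ by Observation~\ref{obs}(c), since $\frac23q(1-q)\le\frac16$.
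\end{proof}

\section{Analysis of the Triangles}\label{sec:tri}

In this section we prove Lemma~\ref{lem:tri}, according to the number of edges among $u,v,w$. Let $t=\sum_{S\supseteq\{u,v,w\}}z_S$. For lengths $a,b$ we abbreviate $q_a=q(a)$, and likewise $p_a,B_a,e_a,h_a$. We also write $h_{ab}=\min\{h_a,h_b\}$. The shared threshold enters through the next lemma.

\begin{lemma}\label{lem:joint}
Let $uv$ and $uw$ be edges of lengths $a\le b$, and let $u$ be the pivot. The probability that $w$ joins and $v$ does not is $h_{ab}(1-b-t)$. Moreover, $0\le1-b-t\le a$.
\end{lemma}

\begin{proof}
By Observation~\ref{obs}(a), if $v$ is forced to stay out then so is $w$, and if $w$ is forced to join then so is $v$. So the event occurs exactly when neither is forced, $w\in S$ and $v\notin S$. Finally, $1-b-t=\Pr[w\in S,\,v\notin S]\le\Pr[v\notin S]=a$.
\end{proof}

\subsection{Warm-up: at most one edge}

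Here all terms $K$ vanish, and for each pivot the other two vertices join independently.

Suppose there is no edge, and let $r_1,r_2,r_3$ be the values of $r$ on the three pairs. The pivot opposite the third pair decides it with probability at least $(r_1+r_2)/2$. It therefore contributes at most $r_1r_2-r_3(r_1+r_2)$. The three contributions sum to at most $0$.

Suppose there is one edge, with values $p$ and $B$, and two non-edges, with values $r_1$ and $r_2$. Since $1-B\le p$, the pivot opposite the edge contributes
\[
(1-B)(r_1+r_2-r_1r_2)-r_1r_2\le p(r_1+r_2).
\]
The other two pivots contribute at most $pr_1-2r_2p$ and $pr_2-2r_1p$. Again the sum is at most $0$.

\subsection{Three edges}

Let the lengths be $a\le b\le c$. For each side $i\in\{a,b,c\}$, let $N_i$ be the probability that neither endpoint of that side joins when the opposite vertex is the pivot. For side $c$ we have $\Gamma=q_a+q_b-2N_c-B_c(1-N_c)$ and $K=N_c-q_aq_b$, and similarly for the other sides. Thus
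\begin{equation}\label{eq:form1}
\Psi=\Psi_0+\sum_i\big(B_i-\tfrac23\big)N_i,\qquad
\Psi_0=\sum_i(2q_i-B_i)-\tfrac43(q_aq_b+q_aq_c+q_bq_c).
\end{equation}

Put $d=1-c-t$. Lemma~\ref{lem:joint} gives $0\le d\le a+b-c\le a$. It also gives $N_a=q_b-D_a$, $N_b=q_a-D_b$ and $N_c=q_a-D_c$, where
\[
D_a=h_{bc}\,d,\qquad D_b=h_{ac}\,d,\qquad D_c=h_{ab}\,(d+c-b).
\]
Substituting these and $B_i=\frac43q_i+e_i$ into~\eqref{eq:form1} gives a second form:
\begin{equation}\label{eq:form2}
\Psi=\tfrac23(q_c-q_a)(1-2q_b)-e_a(1-q_b)-(e_b+e_c)(1-q_a)+\sum_i\big(\tfrac23-B_i\big)D_i .
\end{equation}

\paragraph{Case 1: $b\ge\frac12$.}
If $B_a\ge\frac23$, every term of~\eqref{eq:form2} is nonpositive. So let $B_a<\frac23$, which implies $a<\frac12$. Drop the terms with $D_b$ and $D_c$, and use $D_a\le a$, $q_c\ge\frac12$ and $e_b,e_c\ge\frac5{168}$:
\[
\Psi\le\tfrac23(\tfrac12-q_a)(1-2q_b)-e_a(1-q_b)-\tfrac5{84}(1-q_a)+(\tfrac23-B_a)a .
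\]
The coefficient of $q_b$ is $B_a-\frac23<0$, so we may lower $q_b$ to $\frac12$. It remains to show
\begin{equation}\label{eq:case1}
(\tfrac23-B_a)a-\tfrac12e_a\le\tfrac5{84}(1-q_a).
\end{equation}
If $a\le\frac7{22}$, then $q_a=0$. Using $a^2\ge\frac a3-\frac1{36}$, the left side of~\eqref{eq:case1} is
\[
\tfrac23a-1.4a^2-2.8a^3\le\tfrac{67}{90}a-\tfrac73a^2<0.0594<\tfrac5{84}.
\]
Otherwise write $a=\frac12-\sigma$. Then $\frac23-B_a\le2.8\sigma-\frac1{30}$, so the left side is at most $-\frac1{30}+\sigma-4.2\sigma^2<0.027$. The right side is at least $\frac5{168}>0.029$.

\paragraph{Case 2: $b<\frac7{22}$.}
Here $q_a=q_b=0$ and all $N_i$ vanish. Since $a+b\ge c$, we have $B_a+B_b\ge1.4c^2$. So $\Psi\le2q_c-4.2c^2\le0$ by Observation~\ref{obs}(d).

\paragraph{Case 3: $a<\frac7{22}\le b<\frac12$.}
Write $b=\frac12-s$, $c=\frac12+g$ and $\omega=a+b-c$. Then $a=s+g+\omega$ and $0\le\omega<\frac7{22}$, while $g\ge-s$ may be negative. Let $\zeta=\frac12+\frac94g-q_c$. We have $\zeta\ge0$, with $\zeta=|g|/2$ if $g<0$, and
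\[
e_c=\tfrac1{30}-\tfrac15g+2.8g^2+\tfrac43\zeta .
\]
In this case $q_a=D_b=D_c=0$, $D_a\le\omega$ and $e_a=B_a<\frac23$. So~\eqref{eq:form2} gives
\[
\Psi+\tfrac1{15}\le\tfrac{29}{30}s+\tfrac15g+\tfrac23\omega-2.8(s^2+g^2)+8.25sg-\tfrac12B_a-B_a(2.75s+\omega)-\tfrac43\zeta .
\]
Substitute $B_a=2.8a^2$ in its first occurrence, and use the tangent bound $B_a\ge0.84a-0.063$ in the second. This yields
\begin{align*}
\Psi+\tfrac1{15}\le{}&1.14s+0.2g+0.73\omega-6.51s^2-4.2g^2-2.24\omega^2\\
&+3.14sg-5.95s\omega-3.64g\omega-\tfrac43\zeta .
\end{align*}
The last two terms add up to at most $-1.6g\omega$. This is clear for $g\ge0$, and for $g<0$ it follows from $2.04\,\omega\le\frac23$. After this replacement, the terms containing $g$ add up to at most $(0.2+3.14s-1.6\omega)^2/16.8$. Expanding this square, and then maximizing over $s$ and over $\omega$, we get
\begin{align*}
\Psi+\tfrac1{15}&\le0.0024+1.215s+0.692\omega-5.92s^2-6.54s\omega-2.08\omega^2\\
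&\le0.0648+0.021\omega-0.27\omega^2\ <\ 0.0653\ <\ \tfrac1{15}.
\end{align*}

\paragraph{Case 4: $\frac7{22}\le a\le b<\frac12$.}
Write $a=\frac12-\sigma$ and $b=\frac12-s$, with $0<s\le\sigma\le\frac2{11}$.

If $B_a>\frac23$, then $\sigma<\frac1{80}$, so $1-2q_b<0.07$. In this situation~\eqref{eq:form2} gives
\[
\Psi\le\tfrac23\cdot0.07-\tfrac12\big(\tfrac1{30}+\tfrac1{30}+\tfrac5{168}\big)<0 .
\]

Now let $B_a\le\frac23$. We claim that $N_a\ge N_b\ge N_c$. The second inequality holds because $h_{ac}\le h_a=h_{ab}$. The first holds because
\[
q_b-q_a=h_bb-h_aa\ge(h_b-h_a)a\ge(h_{bc}-h_{ac})d .
\]
Put $k=\sum_i(B_i-\frac23)$. If $k\le0$, Chebyshev's sum inequality gives $\sum_i(B_i-\frac23)N_i\le0$. If $k>0$, then $B_a\le\frac23<B_c$, and so $\sum_i(B_i-\frac23)N_i\le kN_b\le kq_a$. By~\eqref{eq:form1}, it suffices to prove
\begin{equation}\label{eq:goal4}
\Psi_0\le0\qquad\text{and}\qquad\Psi_0+kq_a\le0 .
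\end{equation}
We will use two linear bounds:
\begin{equation}\label{eq:lin}
B(\tfrac12-\xi)\le0.7-2.25\xi\quad(0\le\xi\le\tfrac2{11}),\qquad
B(\tfrac12+\xi)\le0.7+3.5\xi\quad(0\le\xi\le\tfrac29).
\end{equation}

\emph{Suppose $c\le\frac12$.} Write $c=\frac12-s'$ and $\ell=\sigma+s+s'$. Then
\[
\Psi_0=-0.1+\tfrac{29}{30}\ell-2.8\ell^2-\tfrac{269}{60}(\sigma s+\sigma s'+ss')<-0.016 .
\]
If $k>0$, then~\eqref{eq:lin} gives $kq_a\le0.05-1.125\ell$, so $\Psi_0+kq_a\le-0.05$. This proves~\eqref{eq:goal4}.

\emph{Suppose $c>\frac12$.} Both expressions in~\eqref{eq:goal4} are nonincreasing in $B_c$, and $q$ is constant after $\frac{13}{18}$. So we may assume $c=\frac12+g$ with $0<g\le\frac29$. With $\ell=\sigma+s$,
\[
\Psi_0=-0.1+\tfrac{29}{30}\ell-2.8\ell^2-\tfrac{269}{60}\sigma s+(8.25\ell-1.3)g-2.8g^2 .
\]
If $\ell\le\frac2{11}$, this is at most $-0.016+0.2g-2.8g^2<0$. If $\ell=\frac2{11}+\nu$ with $\nu>0$, then $(\frac2{11}-\sigma)(\frac2{11}-s)\ge0$ gives $\sigma s\ge\frac2{11}\nu$. Using $\frac{13}{15}\ge3.9g$, we obtain
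\begin{align*}
\Psi_0&\le-0.016-\tfrac{13}{15}\nu-2.8\nu^2+(0.2+8.25\nu)g-2.8g^2\\
&\le-0.016+(4.35g\nu-2.8\nu^2)+0.2g-2.8g^2\ \le\ -0.016+0.2g-1.1g^2\ <\ 0 .
\end{align*}
This is the first half of~\eqref{eq:goal4}.

For the second half, \eqref{eq:lin} gives
\[
\Psi_0+kq_a\le\Psi_0+(0.1+3.5g-2.25\sigma-2.25s)(0.5-2.75\sigma).
\]
The right side is a convex quadratic in $\sigma$, so we check $\sigma=\frac2{11}$ and $\sigma=s$. At $\sigma=\frac2{11}$ it equals $\Psi_0<0$. At $\sigma=s$, using $0.59\ge2.65g$, it is at most
\begin{align*}
&-0.05-0.59s-3.3s^2+6.875sg+0.45g-2.8g^2\\
&\qquad\le-0.05+(4.225gs-3.3s^2)+0.45g-2.8g^2\ \le\ -0.05+0.45g-1.4g^2\ <\ 0 .
\end{align*}
This completes the case of three edges.

\subsection{Two edges}

Let $uv$ and $uw$ be edges of lengths $a\le b$, and let $vw$ be a non-edge. Put $r=r(y_{vw})$. With pivot $u$, let $P$ be the probability that both $v$ and $w$ join, and $U$ the probability that at least one does. By Lemma~\ref{lem:joint},
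\[
P=p_b-h_{ab}(1-b-t),\qquad U=p_a+h_{ab}(1-b-t),\qquad(1-a-b)_+\le t\le1-b .
\]
We have $\Gamma_u(vw)=P-2rU$ and $K_u(vw)=P-p_ap_b$. Also $\Gamma_v(uw)=(1-B_b)(p_a+rq_a)-rp_a$, and symmetrically for $\Gamma_w(uv)$. Therefore
\begin{equation}\label{eq:two}
\Psi=\tfrac73P-\tfrac43p_ap_b+(1-B_b)p_a+(1-B_a)p_b-r\,(2U+J),
\end{equation}
where, by Observation~\ref{obs}(c),
\[
J=p_a+p_b-(1-B_b)q_a-(1-B_a)q_b\ \ge\ 2p_ap_b\ \ge\ 0 .
\]

Since $y_{vw}\ge t$, replacing $r$ by $r(t)$ can only increase~\eqref{eq:two}. From now on $\Psi$ denotes the resulting function of $a,b,t$. The function $r(t)$ is concave and nondecreasing, while $2U+J$ is affine, nonnegative and nonincreasing in $t$. Their product is concave, so $\Psi$ is convex in $t$. It suffices to check the two ends of the range of $t$.

\paragraph{Case 1: $t=1-b$.}
Now $P=p_b$ and $U=p_a$. If $p_b=0$, then $B_b>1$ and $\Psi\le0$ by~\eqref{eq:two}. So let $b<\frac{13}{18}$. With $g=(b-\frac12)_+$ we have
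\[
r(t)=\tfrac34-3g^2\ge\tfrac34-\tfrac23g\ge\bar r,\qquad\text{where }\bar r=\min\{0.75,\ 0.6+0.3p_b\}.
\]
Hence
\begin{equation}\label{eq:top}
\Psi\le p_b+\tfrac43p_bq_a+(1-B_b)(p_a+\bar rq_a)+(1-B_a)(p_b+\bar rq_b)-\bar r(3p_a+p_b).
\end{equation}
If $q_a=0$, then $B_a\ge0$ and $B_b\ge q_b$ bound the right side by $3p_b-2\bar r(1+p_b)$. This is nonpositive, as $\bar r=0.75$ for $p_b\ge\frac12$ and $\bar r\ge0.6$ always.

If $q_a>0$, replace $B_a$ and $B_b$ in~\eqref{eq:top} by the lower bounds $q_a+\frac16$ and $q_b+\frac16$. The result is affine in $q_a\in[0,q_b]$, and the previous paragraph covers $q_a=0$. At $q_a=q_b$, writing $p=p_b$, it equals
\[
2p+\tfrac23p^2-\bar r\big(\tfrac13+\tfrac53p+2p^2\big)=
\begin{cases}
-\frac14+\frac34p-\frac56p^2&p\ge\frac12,\\[2pt]
-\frac15+\frac9{10}p-\frac{31}{30}p^2-\frac35p^3&p\le\frac12.
\end{cases}
\]
After dropping the cubic term, both polynomials have negative discriminant, so both are negative.

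\paragraph{Case 2: $t=0$ and $a+b>1$.}
Here $r(t)=0$. If $a\ge\frac12$, then $P=0$. For $x\ge\frac12$ we have $1-B(x)\le1-\frac43q(x)\le\frac23p(x)$, and so~\eqref{eq:two} gives $\Psi\le0$.

If $a<\frac12$, then $P=(p_b-h_a(1-b))_+$, which is nonincreasing in $b$. The other terms of~\eqref{eq:two} have a nonincreasing sum as well. This is clear for $b>\frac{13}{18}$, and for $\frac12<b<\frac{13}{18}$ the derivative of their sum is
\[
3p_a-5.6\,b\,p_a-\tfrac94(1-B_a)\le0.2-\tfrac94\cdot0.3<0 .
\]
So we may lower $b$ to $1-a$, which falls under the next case.

\paragraph{Case 3: $t=1-a-b\ge0$.}
Since $a\le b\le1-a$, Observation~\ref{obs}(a) gives $h_{ab}=h_a$. Thus $P=1-q_a-q_b$ and $U=1$, and
\begin{equation}\label{eq:bottom}
\Psi=(1-r(t))M-1-\tfrac43q_aq_b-B_a-B_b,\qquad
M=2+J=2+2P+B_bq_a+B_aq_b .
\end{equation}
We have $2\le M\le4$. The upper bound holds because $B_a<2$, and because $q_a>0$ implies $b<\frac{15}{22}$ and $B_b<2$. We also have $B_a+B_b\ge1.4(1-t)^2$.

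If $t\ge\frac14$, then $(\frac12-t)_+\le\frac13(1-t)$, and therefore
\[
\Psi\le4(1-r(t))-1-1.4(1-t)^2=12(\tfrac12-t)_+^2-1.4(1-t)^2\le0 .
\]
Assume from now on that $t<\frac14$. There are three subcases.

\emph{(3a) $\frac7{22}\le a\le b\le\frac12$.}
Here $P=\frac{11}4t$. Moreover, $M\le2+2P+0.7(1-P)$ and $q_aq_b\ge\frac14-\frac P2$. So
\begin{align*}
\Psi&\le(1-3t+3t^2)(2.7+3.575t)-\tfrac43+\tfrac{11}6t-1.4(1-t)^2\\
&=-\tfrac1{30}+\tfrac{13}{120}t-4.025t^2+10.725t^3\ \le\ -\tfrac1{30}+\tfrac{13}{120}t\ <\ 0 .
\end{align*}

\emph{(3b) $a\ge\frac7{22}$ and $b=\frac12+g>\frac12$.}
Fix $b$, and let $p=p_b\le\frac12$. Write $\Psi=F(a)-r(t)M$, where
\[
F(a)=3-2q_a-2q_b-\tfrac43q_aq_b-B_bp_a-B_ap .
\]
Direct expansion gives
\[
F(1-b)=-\tfrac1{30}+\tfrac{59}{60}g-8.55g^2-1.4g^3<-\tfrac1{30}+0.029<0 .
\]
On $[\frac7{22},1-b]$ we have $-F'(a)=\frac{11}4(2-e_b)+5.6\,a\,p\le5.5+2.8p$. Hence
\[
\Psi\le t\,\big(5.5+2.8p-3(1-t)M\big).
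\]
Next, $\frac{11}4t\le\frac{11}4t+\frac g2=P\le p$ and $p_a=1-p+P$. As $M\ge2+2p_ap$, it is enough to show
\[
6(1-t)\big(1+p-p^2+\tfrac{11}4pt\big)\ge5.5+2.8p\qquad\text{for }0\le t\le\tfrac4{11}p .
\]
The left side is concave in $t$. At $t=0$ it is at least $6+3p$. At $t=\frac4{11}p$ it equals $6(1-\frac4{11}p)(1+p)\ge6+2.7p$. Both values exceed $5.5+2.8p$.

\emph{(3c) $a<\frac7{22}$.}
Here $q_a=0$ and $b>\frac34-\frac7{22}>\frac7{22}$. Fix $b$ and increase $a$, so that $t=1-a-b$ decreases. By~\eqref{eq:bottom}, the derivative of $\Psi$ is
\[
r'(t)M-5.6a\big(1-(1-r(t))q_b\big)\ge\tfrac32\cdot2-5.6\cdot\tfrac7{22}>0 .
\]
So we may continue until $a=\frac7{22}$ or $t=0$. In the first event, (3a) or (3b) applies. In the second, $b\ge\frac{15}{22}$, and $\Psi\le3-2q_b-B_b\le3-\frac{20}{11}-1.3<0$.

\medskip
This proves Lemma~\ref{lem:tri}, and with it Lemma~\ref{lem:step} and Theorem~\ref{thm:round}. \qed

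\section{Faster Implementation of the Rounding}\label{sec:fast}

In this section we make Phase 2 local. We assume that all nonzero entries of $z$ are at least $\Delta$, as in Theorem~\ref{thm:fastlp}. A \emph{set} now means a set in the support of $z$. Each vertex lies in at most $1/\Delta$ sets.

Call $u$ and $v$ \emph{partners} if some set contains both, and \emph{twins} if they lie in the same sets. Both notions allow $u=v$. Only partners of a pivot can join it. A pair is \emph{fractional} if $0<x_{uv}<1$. Let $f_v$ be the number of fractional pairs at $v$, and $f=\frac12\sum_vf_v$. Every pair with positive LP cost has LP cost at least $\Delta$, so $f\le\obj(z)/\Delta$.

Let $L_v$ be the size of the largest set containing $v$. For $\eps\le1/2$, put
\[
\eta=\eps\Delta,\qquad\Lambda=\frac1{\eta\Delta},\qquad I=\Lambda\Big(1+\frac{\ln\Lambda}\eta\Big),\qquad R=\lceil6I\rceil .
\]

\begin{tcolorbox}
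\textbf{Local-Rounding$(z,\eps)$}
\begin{enumerate}
\item Run Phase 1. The steps below concern only the surviving vertices.
\item Draw a uniform $\xi\in[0,1)$. Put each $v$ in the \emph{group} numbered $\lfloor\eta\log_\Lambda L_v+\xi\rfloor$.
\item Give each $v$ an exponential clock of rate $1$ and the \emph{deadline} $1/(\eta L_v)$. Process these events in order of time.
\begin{itemize}
\item When the clock of an unclustered vertex $u$ rings, run Pivot-Step with pivot $u$ on the unclustered vertices of its group.
\item When an unclustered vertex reaches its deadline, form a cluster from its unclustered twins.
\end{itemize}
\item Call a vertex \emph{early} if its clock rings before its deadline. A \emph{chain} is a sequence of early vertices of one group, with strictly decreasing clocks, in which consecutive vertices are partners. Call $v$ \emph{deep} if a partner of $v$ in its group starts a chain of $R$ vertices. Remove the deep vertices from their clusters, and cluster them by twin classes.
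\end{enumerate}
\end{tcolorbox}

Twins survive Phase 1 together. They have the same group and deadline, and they are deep together.

\begin{lemma}\label{lem:local}
The expected cost of Local-Rounding is at most $(1.35+23\eps)\,\obj(z)$.
\end{lemma}

\begin{proof}
The clocks are memoryless, so each pivot is uniform among the unclustered vertices of its group. By Lemma~\ref{lem:step}, the pairs decided by pivots are paid for by their budgets, in expectation.

Consider a pair that is split between groups or is decided at a deadline. If it is a non-edge, it is a disagreement only if its endpoints are twins, and then its budget is $3/2$. An edge between twins is not cut in these ways, and an edge with $B\ge1$ is paid for by its budget. This leaves the fractional edges with $B<1$, which we call \emph{light}. A light edge has length below $0.6$, so $p>1/4$ on it.

By the proof of Theorem~\ref{thm:round}, it remains to bound three costs: light edges split between groups, light edges decided at deadlines, and Step 4.

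\emph{Groups.} A pair whose $L$-values differ by a factor of at most $\Lambda$ is split with probability at most $\eta$. Now suppose that $v$ has a partner $w$ with $L_w<L_v/\Lambda$. Each such $w$ shares with $v$ a set of size less than $L_v/\Lambda$, so there are at most $L_v/(\Lambda\Delta)=\eta L_v$ of them. Such a set contains all twins of $v$, so $f_v\ge L_v/2$. In total, at most $\eta f+\sum_v2\eta f_v=5\eta f$ fractional pairs are split in expectation.

\emph{Deadlines.} Every fractional pair $vw$ satisfies
\begin{equation}\label{eq:heavy}
\max\{f_v,f_w\}\ge\tfrac12\max\{L_v,L_w\}.
\end{equation}
To see this, let $L_v\ge L_w$ and take a largest set containing $v$. Each member that is not a twin of $v$ forms a fractional pair with $v$. Each member that is a twin of $v$ forms one with $w$.

Let $n_u(\tau)$ count the light edges at $u$, inside its group, that are undecided just before time $\tau$. This count is nonincreasing in $\tau$, and $u$ is clustered at rate at least $n_u(\tau)/4$. Hence $\E\int_0^\infty n_u(\tau)\,d\tau\le4$, and so $\E[n_u(\tau)]\le4/\tau$. By~\eqref{eq:heavy}, a light edge decided at a deadline is counted in $n_u(1/(2\eta f_u))$ for one of its endpoints $u$. The expected number of these edges is thus at most $\sum_u8\eta f_u=16\eta f$.

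\emph{Deep vertices.} Fix a group, with $L$-values in $[L,L\Lambda^{1/\eta}]$. A vertex with deadline at least $\tau$ lies only in sets of size at most $1/(\eta\tau)$. So any vertex has at most
\[
\lambda(\tau)=\frac1\Delta\min\Big\{L\Lambda^{1/\eta},\frac1{\eta\tau}\Big\}
\]
partners in the group with deadline at least $\tau$, and it has none if $\tau>1/(\eta L)$. We have $\int_0^{1/(\eta L)}\lambda(\tau)\,d\tau=I$.

The clocks are independent and have density at most $1$. Integrating over decreasing sequences of times, the expected number of chains of $R$ vertices that start at a partner of $v$ in its group is at most $I^R/R!\le2^{-R}\le\eta$. So $v$ is deep with probability at most $\eta$.

After Step 4, a pair with a deep endpoint is a disagreement only if its LP cost is positive. There are at most $\obj(z)/\Delta$ such pairs. Step 4 therefore adds at most $2\eta\,\obj(z)/\Delta$ in expectation.

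The three costs sum to at most $23\eta\,\obj(z)/\Delta=23\eps\,\obj(z)$.
\end{proof}

\section{MPC, Sublinear and Streaming Implementations}

We first explain how to compute the output of Local-Rounding. In Phase 1, each vertex joins the earliest of its sets, provided that this set rings before time $\ln2.6$. The values $L_v$, the groups and the twin classes are found by sorting the at most $n/\Delta$ incidences between vertices and sets.

Next we list all triples $(u,S,v)$ with $u$ early and $u,v\in S$. A vertex $u$ is early with probability at most $1/(\eta L_u)$, and it then starts at most $L_u/\Delta$ triples. So the list has expected length at most $\Lambda n$. Summing over $S$ gives $y_{uv}$ for each listed pair. We learn whether $uv\in E$ by an edge query, or in MPC by sorting the list together with $E$. Each early vertex $u$ now draws the randomness of its pivot step in advance. This determines which partners in its group it \emph{invites}, meaning that they would join it.

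An early vertex becomes a pivot exactly when no earlier pivot invites it. Hence $R$ passes over the list identify the early vertices that start a chain of $R$ vertices, and determine which of the other early vertices are pivots. This identifies the deep vertices. Any vertex that is neither deep nor a pivot joins the earliest pivot that invites it before its deadline. If there is none, it is clustered with its twins that are in the same situation.

Each pass takes near-linear time in the length of the list, or $O(1)$ MPC rounds. When $\Delta=\poly(\eps)$, both $\Lambda$ and $R$ are $\poly(1/\eps)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps$ is small, and we rescale it by a constant at the end.

For (i), apply Theorem~\ref{thm:round} to the solution from Theorem~\ref{thm:gs}. By Markov's inequality, one run costs at most $(1.35+O(\eps))\opt$ with probability at least $\eps/2$. Return the best of $O(\eps^{-1}\log n)$ runs. Part (iii) then follows from Theorem~\ref{thm:akp}.

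For (ii), combine Theorem~\ref{thm:fastlp} with Lemma~\ref{lem:local} and the implementation above.

For (iv), use the same combination, and abandon a run if its list would have more than $4\Lambda n/\eps$ entries. With probability at least $\eps/4$, a run completes and costs at most $(1.35+O(\eps))\opt$. Execute $O(\eps^{-1}\log n)$ independent runs in parallel, each with its own call to the LP solver. The cost of a clustering is determined by its cluster sizes and the number of edges it cuts, so the best run can be selected in $O(1)$ further rounds.
\end{proof}

\end{document}
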